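\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\Sph}{\mathrm{Sph}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Thompson's group $F$ is not uniformly non-amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Thompson's group $F$ has generating pairs with arbitrarily small isoperimetric constant. In fact, the free metabelian group of rank $2$ is a limit of $F$ in the space of marked groups, and a random pair of elements of $F$ is such an ``almost metabelian'' generating pair with positive probability. We also prove that neither Thompson's group $T$ nor the Lodha--Moore group is uniformly non-amenable.
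\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $S$. The \emph{isoperimetric constant} $\iota(G,S)$ is the infimum of $|\partial A|/|A|$ over the non-empty finite sets $A\subseteq G$, where $\partial A$ is the set of edges of the Cayley graph which join $A$ to its complement. By F{\o}lner's criterion, $G$ is amenable exactly when $\iota(G,S)=0$. In 2005, Arzhantseva, Burillo, Lustig, Reeves, Short and Ventura \cite{ABLRSV} called a group \emph{uniformly non-amenable} if its isoperimetric constants have a positive lower bound which does not depend on $S$.\footnote{They count the vertices of $A$ which lie on an edge of $\partial A$, instead of the edges. This can only decrease the constant, so all the results below hold for their definition. A closely related notion was studied by Osin \cite{Os}.} They proved that this holds for non-elementary hyperbolic groups, for large groups and for free Burnside groups of large odd exponent, and that it fails for the non-solvable Baumslag--Solitar groups. They also observed that it implies uniform exponential growth. Hence the theorem of Sauer and Schesler \cite{SS}, that Thompson's group $V$ has non-uniform exponential growth, shows that $V$ is not uniformly non-amenable.

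In this paper we settle the question for Thompson's group $F$. For many years the search for finite subsets of $F$ with small boundary was driven by the amenability problem. Belk and Brown \cite{BB} proved that $\iota(F,\{x_0,x_1\})\le\frac12$ for the standard generators, and Guba \cite{Gu1} proved that the inequality is strict. Estimates for other generating sets are surveyed in \cite{Gu2}. In September 2026, OpenAI \cite{OAI} proved that $F$ is non-amenable (see also \cite{KL}), so $\iota(F,S)>0$ for every $S$. To our knowledge, it has remained open whether these constants are bounded away from zero.

We approach the question through limits. A $k$-tuple of generators of a group $H$ is a \emph{limit} of $G$ if for every $\ell$ some $k$-tuple of generators of $G$ satisfies exactly the same relations of length at most $\ell$. We then also call $H$ a limit of $G$. Akhmedov, Stein and Taback \cite{AST} proved that the free groups of rank at least $3$ are limits of $F$, and Brin \cite{Br} proved it for rank $2$. Our main result provides an amenable limit. Let $\FF$ be the free group on two letters $X,Y$, let $\FF'$ and $\FF''$ be its first and second derived subgroups, and let $M=\FF/\FF''$ be the free metabelian group of rank $2$. We call a pair $(a,b)$ of elements of a group \emph{$\ell$-close to $M$} if for every $w\in\FF$ of length at most $\ell$,
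$$w(a,b)=1\iff w\in\FF''.$$

\begin{theorem}\label{main}
For every $\ell$ there is an element $b\in F$ such that the pair $(x_0,b)$ generates $F$ and is $\ell$-close to $M$. Thus $M$ is a limit of $F$.
\end{theorem}

One cannot replace $M$ by a nilpotent or polycyclic group, because a finitely presented limit of $F$ maps onto $F$. In the next statement, $\rho(G,S)$ and $\ent(G,S)$ are the spectral radius and the asymptotic entropy of the simple random walk.

\begin{corollary}\label{cor}
For every $\varepsilon>0$ there is a generating pair $S$ of $F$ with
$$\iota(F,S)<\varepsilon,\qquad \rho(F,S)>1-\varepsilon,\qquad \ent(F,S)<\varepsilon .$$
In particular, $F$ is not uniformly non-amenable.
\end{corollary}

The proofs do not use the non-amenability of $F$. Note that the entropy is positive for each individual generating set, as was already shown by Kaimanovich \cite{Ka}.

A related construction appears in the paper \cite{G} of Golan Polak on random generation of $F$. There, arbitrary elements are inserted into a fixed tuple on small dyadic intervals. Inserting them need not destroy generation, and in the last section of \cite{G} a subgroup is recovered by first generating a \emph{natural copy} of $F$ inside it. We also insert elements on small intervals, in our case to force generation while keeping the generators almost commuting. Two older ideas enter here. The first is to place elements at positions with distinct differences and isolate them by commutators, as in the embedding theorems of B.~H.~Neumann and H.~Neumann \cite{NN} and of Hall \cite{Ha}. The second is that moving such positions apart produces metabelian limits of wreath products; see Bartholdi and Erschler \cite{BE} and the ``absorption trick'' in Mimura \cite{Mi}.

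These ideas alone do not suffice, because of the abelianization $\Z^2$ of $F$. When $F$ acts on the real line, every generating set contains an element which is one translation near $-\infty$ and a different translation near $+\infty$. Such an element cannot be confined to small intervals. The new step is to pass from one translation to the other in several stages, far apart from each other, so that each stage contributes only one interval of length $1$ to the support of the commutator with $x_0$.

As in \cite{G}, the construction leaves room for arbitrary further insertions. This gives the following strengthening of the case of pairs in \cite[Theorem 1]{G}. The two models, due to Cleary, Elder, Rechnitzer and Taback \cite{CERT}, are recalled in Section \ref{sec:strat}.

\begin{theorem}\label{random}
Let $\ell\in\mathbb N$. In the sum model and in the max model, the pairs which generate $F$ and are $\ell$-close to $M$ have positive asymptotic density.
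\end{theorem}

The method also applies to groups containing $F$. In the second part of the next theorem, $F$ acts on $\R$ as in Section \ref{sec:line}.

\begin{theorem}\label{over}
The following assertions hold.
\begin{enumerate}
\item[(1)] The group $M$ is a limit of Thompson's group $T$.
\item[(2)] Every group generated by $F$ and finitely many compactly supported homeomorphisms of $\R$ has a metabelian limit.
\end{enumerate}
Hence none of these groups is uniformly non-amenable. This applies in particular to the Lodha--Moore group \cite{LM}.
\end{theorem}

\section{Preliminaries on Thompson's group $F$}

\subsection{$F$ as a group of homeomorphisms of the line}\label{sec:line}

Maps act on the right, and $g^h=h^{-1}gh$. The \emph{support} of a homeomorphism is the set of points which it moves. The standard facts used in this section can be found in \cite{CFP} and \cite{BB}.

We regard $F$ as the group of increasing piecewise linear homeomorphisms of $\R$ which have finitely many breakpoints, all of them dyadic, whose slopes are powers of $2$, and which are translations by integers near $-\infty$ and near $+\infty$. To pass to the usual action on $[0,1]$, write $[v]$ for the dyadic subinterval of $[0,1]$ with binary address $v$. For $n\ge0$, identify $[1^{n+1}0]$ linearly with $[n,n+1]$, and $[0^{n+1}1]$ with $[-n-1,-n]$. The generator $x_0$ then becomes the translation
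$$t\colon x\mapsto x+1 .$$

The group $F$ is torsion-free. Let $\pi\colon F\to\Z^2$ record the two translations at $-\infty$ and $+\infty$. This homomorphism is onto. Its kernel, which consists of the elements with bounded support, is $[F,F]$.

\subsection{Natural copies of $F$}

For a compact interval $I$ with distinct dyadic endpoints, let $F_I$ be the subgroup of elements supported in $I$. It is isomorphic to $F$, so it is generated by two elements. It acts transitively on the dyadic points in the interior of $I$. Its derived subgroup contains $F_J$ for every such interval $J$ lying in the interior of $I$.

\begin{lemma}\label{glue}
If $p<q<r<s$ are dyadic, then $F_{[p,r]}$ and $F_{[q,s]}$ generate $F_{[p,s]}$.
\end{lemma}

\begin{proof}
The subgroup $H$ which they generate is transitive on the dyadic points of $(p,s)$. Fix a dyadic $z\in(q,r)$. Given $g\in F_{[p,s]}$, choose $h\in H$ such that $gh$ fixes $z$. Then $gh\in F_{[p,z]}F_{[z,s]}\subseteq H$.
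\end{proof}

\subsection{Tree-diagrams and the two stratifications}\label{sec:strat}

This subsection is needed only for Theorem \ref{random}. The \emph{size} $|g|$ of $g\in F$ is the number of carets in either tree of its reduced tree-diagram. Let $r_n$ be the number of elements of size $n$. Let $\Sph^{sum}(n)$ and $\Sph^{max}(n)$ be the sets of unordered pairs in which the sum, respectively the maximum, of the two sizes is $n$. A set of pairs has \emph{positive asymptotic density} in one of these models if the proportion of the $n$-th sphere which it occupies has positive lower limit.

\begin{lemma}[{\cite[Lemmas 6, 10 and 13]{CERT}}]\label{count}
For each integer $k$ we have $r_{n-k}/r_n\to(8+4\sqrt3)^{-k}$ as $n\to\infty$. For $n\ge2$,
$$|\Sph^{sum}(n)|\le r_{n+1}\qquad\text{and}\qquad|\Sph^{max}(n)|\le 2r_n^2 .$$
\end{lemma}

For a binary word $v$, let $g_{[v]}$ be the copy of $g$ supported in $[v]$. Suppose that $v=v_0w$, where $v_0$ is a branch of the range tree in the reduced tree-diagram of $f$. Then for $g\ne1$ the reduced tree-diagram of $f\cdot g_{[v]}$ is obtained by attaching that of $g_{[w]}$ to the corresponding pair of leaves (see \cite[Section 2.4]{G}). Hence
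\begin{equation}\label{size}
|f\cdot g_{[v]}|=|f|+|w|+|g|\qquad(g\neq1).
\end{equation}

\subsection{Limits and the free metabelian group}

Let $C=XYX^{-1}Y^{-1}$. The group $\FF'$ is the fundamental group of the square grid, and the loops around the unit squares form a free basis
$$C^{Y^jX^i},\qquad (i,j)\in\Z^2 .$$
For each $\ell$, fix an integer $r(\ell)\ge\ell$ such that every $w\in\FF'$ of length at most $\ell$ is a word in the basis elements with $|i|,|j|\le r(\ell)$.

\begin{lemma}\label{disjoint}
Let $a,b$ be permutations of a set and let $c=aba^{-1}b^{-1}$. Assume that $c$ has infinite order and that the elements $c^{b^ja^i}$ with $|i|,|j|\le r(\ell)$ have pairwise disjoint supports. If $w\in\FF'$ has length at most $\ell$, then $w(a,b)=1$ if and only if $w\in\FF''$.
\end{lemma}

\begin{proof}
These conjugates of $c$ form a basis of a free abelian group. So $w(a,b)=1$ exactly when every basis element of $\FF'$ has exponent sum zero in $w$.
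\end{proof}

\begin{lemma}\label{limit}
Let $(H,S)$ be a limit of $G$ and let $\varepsilon>0$. If $H$ is amenable, then $G$ has a generating tuple $S'$ with $\iota(G,S')<\varepsilon$ and $\rho(G,S')>1-\varepsilon$. If $(H,S)$ is $M$ with its standard generators, one can also require $\ent(G,S')<\varepsilon$.
\end{lemma}

\begin{proof}
Suppose that $S'$ and $S$ satisfy the same relations up to a large length. Then large balls in the two Cayley graphs are isomorphic, so a given F{\o}lner set of $H$ can be copied into $G$. Moreover, for a given $n$, the distributions $\mu^{*n}$ of the two walks after $n$ steps have the same return probability and the same Shannon entropy $\mathrm H(\mu^{*n})$. Now use the formulas
$$\rho=\sup_n\mu^{*2n}(1)^{1/2n},\qquad \ent=\inf_n\tfrac1n\mathrm H(\mu^{*n}),$$
and Kesten's theorem that $\rho(H,S)=1$ for amenable $H$ \cite{Ke}.

It remains to recall why the walk on $M$ has entropy zero. It projects to the recurrent walk on $\Z^2$, so it visits the abelian subgroup $[M,M]$ infinitely often. A bounded harmonic function on $M$ is therefore determined by its restriction to $[M,M]$. This restriction is harmonic for the induced walk, hence constant by the Choquet--Deny theorem. By the entropy criterion \cite{KV}, the entropy is zero.
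\end{proof}

Since $M$ is amenable, Corollary \ref{cor} follows from Theorem \ref{main} and Lemma \ref{limit}.

\section{Proof of Theorem \ref{main}}

We prove a form of the theorem which allows an arbitrary insertion into each generator. Theorem \ref{main} is the case $h=h'=1$.

\begin{proposition}\label{prop}
For every $\ell$ there exist $b\in F$ and intervals $K,K'$ of the form $[n,n+1]$, $n\in\mathbb N$, with the following property. For all $h\in F_K$ and $h'\in F_{K'}$, the pair $(th,bh')$ generates $F$ and is $\ell$-close to $M$.
\end{proposition}

We begin by breaking $t$ into periodic pieces. Let $I_0=[0,1]$ and $I_1=[\frac12,\frac32]$. If $\delta$ belongs to $F_{I_0}$ or to $F_{I_1}$, then the conjugates $\delta^{t^n}$ have pairwise disjoint supports, and we can form the homeomorphism
$$\widetilde\delta=\prod_{n\in\Z}\delta^{t^n}.$$
It commutes with $t$ and moves every point by less than $1$. It usually has infinitely many breakpoints.

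\begin{lemma}\label{factor}
There are $\sigma_1,\sigma_3\in F_{I_1}$ and $\sigma_2,\sigma_4\in F_{I_0}$ such that $t=\widetilde\sigma_1\widetilde\sigma_2\widetilde\sigma_3\widetilde\sigma_4$.
\end{lemma}

\begin{proof}
Choose $\sigma_1\in F_{I_1}$ taking $1$ to $\frac54$, $\sigma_2\in F_{I_0}$ taking $\frac14$ to $\frac34$, and $\sigma_3\in F_{I_1}$ taking $\frac34$ to $1$. Then $\widetilde\sigma_1\widetilde\sigma_2\widetilde\sigma_3$ takes $0$ to $1$. So $(\widetilde\sigma_1\widetilde\sigma_2\widetilde\sigma_3)^{-1}t$ fixes $1$ and commutes with $t$. It therefore fixes every integer, and it equals $\widetilde\sigma_4$, where $\sigma_4\in F_{I_0}$ is its restriction to $I_0$.
\end{proof}

Let $f_0,g_0$ generate $F_{I_0}$ and let $f_1,g_1$ generate $F_{I_1}$. Put
$$(\delta_1,\dots,\delta_{12})=(f_0,\,f_0^{-1},\,g_0,\,g_0^{-1},\,f_1,\,f_1^{-1},\,g_1,\,g_1^{-1},\,\sigma_4,\,\sigma_3,\,\sigma_2,\,\sigma_1).$$
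The first eight terms will be responsible for generating $[F,F]$, and the last four for the abelianization. We have
\begin{equation}\label{products}
\widetilde\delta_8\cdots\widetilde\delta_1=1\qquad\text{and}\qquad\widetilde\delta_{12}\cdots\widetilde\delta_1=t .
\end{equation}

We may assume that $\ell\ge4$. Let
$$r=r(\ell),\qquad N=2r+13,\qquad D=N+13,\qquad L=10rD .$$
For $1\le p\le14$, let $n_p=2^pL$ and $Z_p=(n_p-\frac L2,n_p+\frac L2)$. The intervals $Z_p$ are pairwise disjoint and have integer endpoints. For $1\le p\le 12$ define
$$y_p=\prod_{n>n_p}\delta_p^{\,t^n},\qquad d_p=\delta_p^{\,t^{n_p}}.$$
Thus $y_p$ is the identity to the left of $n_p+1$ and agrees with $\widetilde\delta_p$ to the right of $n_p+\frac32$. The support of $d_p$ lies in an open interval $J_p=(\alpha_p,\alpha_p+1)$, where $\alpha_p$ is $n_p$ or $n_p+\frac12$. Finally, let
$$y=y_{12}\cdots y_1,\qquad b=yt^N,\qquad K=[n_{13},n_{13}+1],\qquad K'=[n_{14},n_{14}+1].$$

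\begin{lemma}\label{commutator}
The element $b$ belongs to $F$ and moves every point to the right by more than $2r+1$ and less than $D-1$. It equals $t^N$ on $(-\infty,n_1]$ and $t^{N+1}$ on $[n_{12}+14,\infty)$. The commutator $c=tbt^{-1}b^{-1}$ is equal to $d_{12}\cdots d_1$.
\end{lemma}

\begin{proof}
Each $y_p$ moves points by less than $1$, so $y$ moves points by less than $12$. This gives the bounds on the displacement of $b$. The map $y$ is the identity on $(-\infty,n_1]$, and by \eqref{products} it equals $t$ on $[n_{12}+14,\infty)$. On the remaining bounded interval it has finitely many breakpoints, all dyadic, and its slopes are powers of $2$. Hence $y,b\in F$.

By definition, $ty_pt^{-1}=d_py_p$. If $q>p$, then $d_p$ and $y_q$ have disjoint supports and commute. Therefore
$$tyt^{-1}=(d_{12}y_{12})\cdots(d_1y_1)=d_{12}\cdots d_1\,y .$$
Since $b=yt^N$, we get $c=tyt^{-1}y^{-1}=d_{12}\cdots d_1$.
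\end{proof}

The factor $t^N$ does not affect the commutator or the subgroup generated with $t$. Its purpose is to make short words move the support of $c$ off itself.

\begin{lemma}\label{wander}
The intervals $J_pb^jt^i$, for $1\le p\le12$ and $|i|,|j|\le r$, are pairwise disjoint, and $J_pb^jt^i\subseteq Z_p$.
\end{lemma}

\begin{proof}
The inclusion holds because $rD+r+2<L/2$. So it is enough to consider a single $p$. Write $\beta_j=\alpha_pb^j$ for $|j|\le r$. These points lie in $Z_p$, they increase with $j$, and consecutive ones differ by more than $2r+1$. As $\beta_0$ is the left endpoint of the open unit interval $J_p$, no $\beta_j$ lies in the support of $c$.

A point $x$ is fixed by $c$ if and only if $(x+1)b=xb+1$. Hence $b$ maps $(\beta_j,\beta_j+1)$ onto $(\beta_{j+1},\beta_{j+1}+1)$ for $-r\le j<r$. It follows that
$$J_pb^jt^i=(\beta_j+i,\ \beta_j+i+1).$$
Two of these intervals with the same $j$ are distinct integer translates of each other. Two with different values of $j$ have left endpoints at distance more than $(2r+1)-2r=1$. In both cases they are disjoint.
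\end{proof}

Now fix $h\in F_K$ and $h'\in F_{K'}$, and put $a=th$ and $b'=bh'$. Note that
\begin{equation}\label{basis}
\pi(a)=(1,1)\quad\text{and}\quad\pi(b')=(N,N+1)\quad\text{form a basis of }\Z^2 .
\end{equation}
The maps $a,b'$ and their inverses move points by less than $D$. When a word $w$ of length at most $\ell$ is applied to a point $x$ letter by letter, all the points which occur thus stay within $L/10$ of $x$. Using Lemma \ref{commutator}, we obtain
\begin{equation}\label{local}
x\,w(a,b')=
\begin{cases}
x\,w(t,b)&\text{if }x\notin Z_{13}\cup Z_{14},\\
x\,w(th,\,t^{N+1})&\text{if }x\in Z_{13},\\
x\,w(t,\,t^{N+1}h')&\text{if }x\in Z_{14}.
\end{cases}
\end{equation}

\begin{lemma}\label{close}
The pair $(a,b')$ is $\ell$-close to $M$.
\end{lemma}

\begin{proof}
Let $w\in\FF$ have length at most $\ell$. If $w\notin\FF'$, then $w(a,b')\ne1$ by \eqref{basis}. So assume that $w\in\FF'$. The element $c$ is non-trivial and hence has infinite order. By Lemma \ref{wander}, Lemma \ref{disjoint} applies to the pair $(t,b)$. Also, $w(t,b)$ is a product of elements $c^{b^jt^i}$ with $|i|,|j|\le r$ and their inverses, so it is supported in $Z_1\cup\dots\cup Z_{12}$.

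If $w\notin\FF''$, then $w(t,b)$ moves some point of $Z_1\cup\dots\cup Z_{12}$. By \eqref{local}, so does $w(a,b')$.

If $w\in\FF''$, then $w(t,b)=1$. The conjugates of $h$ by powers of $t$ have disjoint supports, so they generate an abelian normal subgroup of $\la t,h\ra$ with cyclic quotient. Thus $\la t,h\ra$ is metabelian, and likewise $\la t,h'\ra$. Hence in each of the three cases of \eqref{local} the point $x$ is fixed, and $w(a,b')=1$.
\end{proof}

The next lemma completes the proof of Proposition \ref{prop}.

\begin{lemma}\label{generate}
The subgroup $H=\la a,b'\ra$ is equal to $F$.
\end{lemma}

\begin{proof}
Let $e=ab'a^{-1}b'^{-1}\in H$. By \eqref{local}, $e$ agrees with $c$ outside $Z_{13}\cup Z_{14}$. So $e$ is supported in $Z_1\cup\dots\cup Z_{14}$ and preserves each $Z_p$. For $p\le 12$ it acts on $Z_p$ as $d_p$.

Let $(i,j)$ be $(1,3)$ or $(5,7)$. Put $s=n_j-n_i$ and $e_*=e^{a^{-s}}\in H$. Since $a$ agrees with $t$ on the integers, $a^{-s}$ maps each $Z_p$ onto $Z_p-s$. Hence $e_*$ is supported in the union of the intervals $Z_p-s$. On $(-\infty,n_{13}]$ the map $a^{-s}$ is the translation $t^{-s}$, so $e_*$ acts on $Z_j-s=Z_i$ as $\delta_j^{\,t^{n_i}}$.

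Suppose that $Z_p-s$ meets $Z_q$. Their centers are multiples of $L$ at distance less than $L$, so they coincide. This means that
$$2^p+2^i=2^q+2^j .$$
As $i\neq j$, it follows that $p=j$ and $q=i$. Thus the supports of $e$ and $e_*$ meet only inside $Z_i$. Both elements preserve $Z_i$, and they act on it as $\delta_i^{\,t^{n_i}}$ and $\delta_j^{\,t^{n_i}}$. Therefore
$$[e,e_*]=[\delta_i,\delta_j]^{\,t^{n_i}} .$$
Conjugating by words in $e$ and $e_*$, we see that $H$ contains the $t^{n_i}$-conjugate of the normal closure of $[\delta_i,\delta_j]$ in $\la\delta_i,\delta_j\ra$. This normal closure is the derived subgroup of $\la\delta_i,\delta_j\ra$. Since $(\delta_1,\delta_3)=(f_0,g_0)$ and $(\delta_5,\delta_7)=(f_1,g_1)$, the group $H$ contains the derived subgroups of $F_{I_0+n_1}$ and of $F_{I_1+n_5}$.

Conjugating by non-positive powers of $a$, we conclude that $H$ contains
$$F_{[n+\frac18,\,n+\frac78]}\qquad\text{and}\qquad F_{[n+\frac58,\,n+\frac{11}8]}$$
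for every integer $n\le n_1$. Consecutive intervals in this family overlap. By Lemma \ref{glue}, $H$ contains every element of $F$ whose support is bounded and lies in $(-\infty,n_1]$. Any element with bounded support is conjugated to one of these by a large negative power of $a$. Hence $[F,F]\le H$, and \eqref{basis} gives $H=F$.
\end{proof}

\section{Random pairs and groups containing $F$}

We first combine Proposition \ref{prop} with the counting argument of \cite{G}.

\begin{proof}[Proof of Theorem \ref{random}]
Take $b,K,K'$ from Proposition \ref{prop}. Choose binary words $v,v'$ with $[v]\subseteq K$ and $[v']\subseteq K'$. We take them long enough that $v$ extends a branch of the range tree of $t$, and $v'$ extends a branch of the range tree of $b$. Define injective maps $\phi,\phi'\colon F\to F$ by
$$\phi(g)=t\cdot g_{[v]},\qquad\phi'(g)=b\cdot g_{[v']}.$$
Every pair $(\phi(g),\phi'(g'))$ generates $F$ and is $\ell$-close to $M$. The latter property does not depend on the order of the pair. The images of $\phi$ and $\phi'$ are disjoint by \eqref{basis}, so distinct choices of $(g,g')$ give distinct unordered pairs. By \eqref{size} there are constants $k,k'$ such that $|\phi(g)|=|g|+k$ and $|\phi'(g)|=|g|+k'$ for all $g\ne1$.

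Let $n$ be large. Taking $g'=x_0$, which has size $2$, we obtain $r_{n-k-k'-2}$ of our pairs in $\Sph^{sum}(n)$. Taking $|g|=n-k$ and $|g'|=n-k'$, we obtain $r_{n-k}r_{n-k'}$ of them in $\Sph^{max}(n)$. By Lemma \ref{count}, the two proportions are at least
$$\frac{r_{n-k-k'-2}}{r_{n+1}}\qquad\text{and}\qquad\frac{r_{n-k}\,r_{n-k'}}{2r_n^2},$$
and both of these have positive limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{over}]
Fix $\ell\ge4$ and keep the notation of the previous section.

(1) Let $P\ge2^{10}L$ be a power of $2$. After rescaling, $T$ is the group of orientation preserving piecewise linear homeomorphisms of $\R/P\Z$ which preserve the dyadic points, have dyadic breakpoints, and have slopes which are powers of $2$. Now $t$ is the rotation by $1$. By \eqref{products}, the map $\bar y=y_8\cdots y_1$ is supported in $[n_1,n_8+14]\subset(L,P-L)$, so it defines an element of $T$. Let $\bar b=\bar yt^N$.

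The computation in Lemma \ref{commutator} shows that $t\bar bt^{-1}\bar b^{-1}=d_8\cdots d_1$, an element of infinite order. The arcs $Z_1,\dots,Z_8$ are disjoint, and the proof of Lemma \ref{wander} takes place inside one of them at a time, so it applies without change. By Lemma \ref{disjoint}, a word $w\in\FF'$ of length at most $\ell$ is trivial at $(t,\bar b)$ if and only if $w\in\FF''$. If $w$ has length at most $\ell$ and exponent sums $(i,j)\neq(0,0)$, then the trajectory of $0$ avoids the support of $\bar y$, and $w(t,\bar b)$ takes $0$ to $i+jN$. Here $0<|i+jN|<P$, because $|i|,|j|\le r<N$. Thus $(t,\bar b)$ is $\ell$-close to $M$.

To see that $H=\la t,\bar b\ra$ is $T$, repeat the proof of Lemma \ref{generate} with $a=t$ and $e=d_8\cdots d_1$. No new overlaps appear on the circle, since $|2^p+2^i-2^q-2^j|L<P-L$ for indices at most $8$. We find that $H$ contains the groups $F_{[n+1/8,\,n+7/8]}$ and $F_{[n+5/8,\,n+11/8]}$ for all $n\in\Z/P\Z$. Any proper closed arc $I$ with dyadic endpoints is the union of a chain of overlapping subarcs of these arcs. So $H$ contains $F_I$ by Lemma \ref{glue}. The subgroups $F_I$ together generate a non-trivial normal subgroup of $T$, and $T$ is simple \cite{CFP}. Hence $H=T$.

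(2) Let $G=\la F,u_1,\dots,u_k\ra$, where the $u_i$ have compact support. Replacing each $u_i$ by a conjugate under an element of $F$, we may assume that $u_i$ is supported in $[-2iL,-2iL+1]$. By Theorem \ref{main}, the tuple $S=(t,b,u_1,\dots,u_k)$ generates $G$.

Let $w$ be a word of length at most $\ell$ in the second derived subgroup of the free group of rank $k+2$. We argue as for \eqref{local}. On the points within $L/2$ of $-2iL$, the element $w(S)$ agrees with the value of $w$ at a tuple of elements of the metabelian group $\la t,u_i\ra$, because $b=t^N$ in that region. On all other points it agrees with $w(t,b,1,\dots,1)$. Deleting the last $k$ letters from $w$ gives an element of $\FF''$ of length at most $\ell$, so this value is trivial as well. Hence $w(S)=1$. Now let $\ell\to\infty$ and pass to a subsequence along which each word is eventually always a relation or eventually never one. The resulting limit of $G$ is metabelian.

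By Lemma \ref{limit}, none of the groups in (1) and (2) is uniformly non-amenable. Finally, in its action on binary expansions, the Lodha--Moore group is generated by $x_0$, $x_1$ and one homeomorphism supported in the dyadic interval $[10]$ (see \cite{LM}). Under the identification of Section \ref{sec:line} this interval becomes $[0,1]\subset\R$, so (2) applies.
\end{proof}

Our limits have exponential growth, so Theorem \ref{over} does not decide the question of Sauer and Schesler \cite{SS} whether $T$ has uniform exponential growth. It does show that a positive answer cannot be deduced from uniform non-amenability.

The proof of Theorem \ref{main} relies on the presence of elements with small support in every part of the line, which a general subgroup of $F$ need not have. This leaves the following question.

\begin{problem}
Does $F$ contain a finitely generated uniformly non-amenable subgroup?
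\end{problem}

\end{document}
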